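\documentclass[onecolumn,notitlepage,amsmath,amssymb,nofootinbib,pra]{revtex4-1}
\usepackage{bm}
\newcommand{\mri}{\mathrm{i}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\vec}[1]{\bm{#1}}

\begin{document}
\title{Rigorous study of weak uncorrelated disorder at the Dirac points of a honeycomb lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the honeycomb tight-binding model with independent, box-distributed on-site energies of small width $W$. The self-consistent Born approximation and the perturbative renormalization group predict that the charge neutrality point is governed by a length exponentially large in $1/W^2$. We derive this scale without approximation. We prove that the density of states of the infinite lattice lies between $\exp(-C/W^2)$ and $\exp(-c/W^2)$ in an exponentially narrow window around the neutrality point. In the same window, we prove that the localization length of every sufficiently wide tube is at least $\exp(c/W^2)$. The proof uses no diagrammatic expansion. It rests on a scale-invariant norm in which the Green's function is self-averaging, and on a triangle inequality for the logarithm of the Green's function. The optimal constants in the exponents are not determined.
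\end{abstract}

\maketitle

\section{Introduction}

According to the scaling theory of Anderson localization~\cite{anderson,abrahams}, a weak random potential of strength $W$ localizes waves in two dimensions, but only over a length $\xi$ with $\ln\xi\propto1/W^2$. This exponential scale is hard to reach. It quickly outgrows any simulated sample, and no finite order of perturbation theory detects it.

On the honeycomb lattice the same difficulty already affects the density of states (DoS) $\nu(E)$. At the charge neutrality point $E=0$, the self-consistent Born approximation (SCBA) produces an exponentially small level broadening~\cite{fradkin,shon}. For box disorder, Lee, Gr\'emaud, Miniatura and Delande~\cite{lee} found the value $3\exp(-6\pi\sqrt3/W^2)$, in units of the hopping energy. They compared the SCBA with recursive Green's function data and concluded that $\nu(0)$ falls off essentially like $\exp(-{\rm const}/W^2)$. They also extracted $\xi(0)$ by finite-size scaling for $W\geq2.5$, weaker disorder being numerically out of reach. Further simulations are reported in Ref.~\cite{fan}. The SCBA has no small parameter at this scale, however~\cite{ntw}. The one-loop renormalization group~\cite{aleiner,ogm} also gives an exponential scale, but without control of the neglected terms or of rare configurations.

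Our purpose is to establish the exponential scale for the lattice model of Ref.~\cite{lee} itself. We set the hopping energy and the nearest-neighbor distance to one, and prove the following. There are constants $b,C,W_0>0$ such that, for $0<W\leq W_0$ and with $L_W$ the largest multiple of 3 not exceeding $e^{b/W^2}$,
\begin{align}
e^{-C/W^2}\leq\nu(E)&\leq L_W^{-1/6} &&\text{for almost every } |E|\leq L_W^{-2/3},\label{eq:mainDoS}\\
\lambda_M(E)&\geq L_W^{1/100} &&\text{for every } |E|\leq\tfrac12L_W^{-2/3}\text{ and every } L_M\geq10L_W.\label{eq:mainxi}
\end{align}
Here $\lambda_M$ is the localization length of an infinitely long tube of circumference $L_M$, as defined in Ref.~\cite{lee}. Equation~\eqref{eq:mainDoS} fixes $\ln\nu$ up to a constant factor. Equation~\eqref{eq:mainxi} is uniform in the width, so it gives $\ln\xi(0)\geq c/W^2$.

Three lines of rigorous work are close to ours. First, for the square lattice, the lower bounds on the localization length known to us are powers of $1/W$~\cite{ssw,chen,bdh}. The largest, $W^{-2-1/13+\delta}$, is due to Black, Drogin and Hern\'andez~\cite{bdh}, from whom we take the idea of combining the Poincar\'e inequality with $\ell^4$ bounds on the Green's function. A recent preprint claims pure point spectrum on that lattice at any disorder~\cite{openai}. For two-dimensional band matrices, Lai and Yang~\cite{laiyang} obtained a lower bound that corresponds to $\exp(W^{-1+\delta})$ when the bandwidth is identified with $1/W$. Second, Gabriel and Rosati~\cite{gabriel} and Deng and Shen~\cite{deng} studied the four-dimensional Laplacian with white noise, where disorder is marginal as it is here. They use renormalized expansions on a finite torus. Third, Wegner's estimates~\cite{wegner,hislop} show that the DoS is positive and at most $1/W$. To our knowledge, Eq.~\eqref{eq:mainxi} is the first proven bound of the predicted order for a two-dimensional lattice with independent on-site disorder. It relies on the Dirac spectrum and says nothing about generic energies.

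Section~\ref{sec:model} defines the model and lists the standard estimates that we use. In Sec.~\ref{sec:se}, we control the Green's function and the self-energy of periodic samples of size up to $\exp(c/W^2)$. In Sec.~\ref{sec:glue}, we develop the tools needed to insert such samples into a much larger system. Section~\ref{sec:results} derives Eqs.~\eqref{eq:mainDoS} and \eqref{eq:mainxi}, and Sec.~\ref{sec:conclusion} lists what remains open. Auxiliary estimates are proved in the Appendices.

\section{Model}\label{sec:model}

The Hamilton operator is
\begin{equation}
H=H_0+V=-\sum_{\langle x,y\rangle}\bigl(|x\rangle\langle y|+|y\rangle\langle x|\bigr)+\sum_xV_x|x\rangle\langle x|,
\end{equation}
where the $V_x$ are independent and uniform on $[-W/2,W/2]$, with $W\leq1$. We write $G(z)=(z-H)^{-1}$ and $G_0(z)=(z-H_0)^{-1}$. Disorder averages are denoted by $\E$ or by a bar. The letters $c$ and $C$ stand for positive constants that may change from line to line, and do not depend on $W$, on the energy or on any size. An unlabeled $\|\cdot\|$ is the operator norm.

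The link vectors are $\vec c_1=(0,1)$ and $\vec c_{2,3}=(\mp\sqrt3/2,-1/2)$. The Bravais lattice is spanned by $\vec a_1=\vec c_2-\vec c_1$ and $\vec a_2=\vec c_3-\vec c_1$, and the cell $\vec R$ holds the \textsc{a}-site $\vec R$ and the \textsc{b}-site $\vec R+\vec c_1$. A plane wave has amplitudes $e^{\mri\vec k\cdot\vec R}v$ in that cell, with $v\in\mathbb C^2$. On plane waves, $H_0$ acts as
\begin{equation}
h(\vec k)=-\begin{pmatrix}0&f(\vec k)\\ f^*(\vec k)&0\end{pmatrix},\qquad f(\vec k)=1+e^{\mri\vec k\cdot\vec a_1}+e^{\mri\vec k\cdot\vec a_2}.
\end{equation}
Let $q(\vec k)$ be the distance from $\vec k$ to the Dirac points $\pm\vec K=\pm(4\pi/3\sqrt3,0)$, modulo the reciprocal lattice. Then $cq\leq|f|\leq Cq$.

The DoS $\nu(E)$ is the density of the averaged eigenvalue distribution per site, in the limit of large periodic samples. To define $\lambda_M$, take a zigzag or armchair tube of circumference $L_M$ and length $L_N$, made of $N$ slices and open at both ends. With $G_{1,N}$ the block of $G(E)$ joining the end slices, we follow Ref.~\cite{lee} and set
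\begin{equation}\label{eq:lambda}
\frac2{\lambda_M(E)}=\limsup_{N\to\infty}\Bigl[-\frac1{L_N}\E\ln\tr\bigl(G_{1,N}G_{1,N}^\dagger\bigr)\Bigr],\qquad \xi=\liminf_{M\to\infty}\lambda_M .
\end{equation}

We use four standard estimates. Each $V_x$ is a $W$-Lipschitz function of a standard Gaussian variable. Gaussian concentration~\cite{maurey} therefore gives, for any set $\mathcal A$ of configurations with $\Prob(\mathcal A)\geq1/4$,
\begin{equation}\label{eq:conc}
\Prob\bigl({\rm dist}(V,\mathcal A)>s\bigr)\leq4e^{-s^2/4W^2},
\end{equation}
the distance being that of $\ell^2$. For the same reason, smooth functions $F(V)$ obey the Poincar\'e inequalities~\cite{pisier}
\begin{equation}\label{eq:poincare}
\E|F-\E F|^p\leq CW^p\,\E\Bigl(\sum_w|\partial F/\partial V_w|^2\Bigr)^{p/2},\qquad p=2,4.
\end{equation}
The Combes--Thomas bound~\cite{aw} reads, for $0<\eta\leq1$,
\begin{equation}\label{eq:ct}
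|G_{xy}(\mri\eta)|\leq2\eta^{-1}e^{-c\eta|x-y|}.
\end{equation}
Finally, let $A$ be a finite real symmetric matrix containing the term $V_x|x\rangle\langle x|$. Let $\cN(A,E)$ count its eigenvalues up to $E$, and let $\mu_x$ be its spectral measure at $x$. The function $V_x\mapsto\cN$ is nonincreasing and varies by at most one. Spectral averaging~\cite{wegner,aw} states that
\begin{equation}\label{eq:average}
\int_v^{v'}dV_x\,\mu_x(dE)=\bigl[\cN(A,E)|_{V_x=v}-\cN(A,E)|_{V_x=v'}\bigr]dE\leq dE .
\end{equation}
If $A$ has $n$ sites, all disordered, this gives Wegner's bound $n|I|/W$ on the mean number of eigenvalues in an interval $I$. In particular, a fixed $E$ is almost surely not an eigenvalue.

\section{Self-energy}\label{sec:se}

In this section the sample is a torus of $L\times L$ cells. We take $L$ a multiple of 3, so that $\pm\vec K$ are allowed momenta, and $z=\pm\mri\eta$ with $1/L\leq\eta\leq1$. The two Green's functions $G(\pm\mri\eta)$ are complex conjugate symmetric matrices. Their averages act on plane waves as $2\times2$ matrices, which define the self-energy:
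\begin{equation}
\overline G(\vec k,z)^{-1}=\cM(\vec k,z)=z-h(\vec k)-\Sigma(\vec k,z).
\end{equation}
The small parameter is $\epsilon=W\sqrt{\ln L}$.

\subsection{A scale-invariant norm}

The clean Green's function decays like $1/|x-y|$. The sum of its fourth power over two regions of size $r$, a distance $r$ apart, is thus of order one for any $r$. This suggests the following norm. For a site $o$ and an integer $r\geq0$, let $\mathcal P_{o,r}$ be the set of pairs $(x,y)$ with $|x-o|\leq r$ and $|y-x|\geq r$, distances being measured on the torus. Put
\begin{equation}
\|X\|_{o,r}^4=\sum_{(x,y)\in\mathcal P_{o,r}}\bigl(|X_{xy}|^4+|X_{yx}|^4\bigr),\qquad\|X\|_*=\max_{o,r}\|X\|_{o,r}.
\end{equation}
The maximum involves at most $CL^3$ nonempty sets. Appendix~\ref{app:clean} shows that $\|G_0\|_*\leq C_0$ for a constant $C_0$. In Appendix~\ref{app:norm} we prove that, for any diagonal matrix $U$ with $\|U\|_2^2=\sum_x|U_x|^2$,
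\begin{equation}\label{eq:algebra}
\|XUY\|_*\leq C\|X\|_*\|U\|_2\|Y\|_* .
\end{equation}
We also prove there that the matrix $S_{xy}=|G_{xy}|^2$ satisfies
\begin{equation}\label{eq:S}
\|S\|\leq C\ln L\,\|G\|_*^2,\qquad\sum_{(x,y)\in\mathcal P_{o,r}}\bigl[(S^2)_{xy}\bigr]^2\leq C(\ln L)^2\|G\|_*^8 .
\end{equation}
It is essential that Eq.~\eqref{eq:algebra} contains no logarithm.

The result of this section is that there are constants $\epsilon_0,s_0>0$ such that, for $\epsilon\leq\epsilon_0$ and $0\leq s\leq s_0$,
\begin{subequations}\label{eq:torus}
\begin{align}
\Prob\bigl(\|G-G_0\|_*>C(\epsilon+s)\bigr)&\leq Ce^{-s^2/4W^2},\label{eq:torusa}\\
\E\|G\|_*^8&\leq C,\label{eq:torusb}\\
\|\Sigma(\vec k,z)\|&\leq C\epsilon^2\bigl(q(\vec k)+\eta\bigr).\label{eq:torusc}
\end{align}
\end{subequations}
We first derive these bounds from the assumption
\begin{equation}\label{eq:hyp}
\Prob(\|G\|_*\leq3C_0)\geq1/2,
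\end{equation}
and remove the assumption in Sec.~\ref{sec:close}.

\subsection{Fluctuations}

Suppose that $\|G(V)\|_*\leq3C_0$. Apply Eq.~\eqref{eq:algebra} to Dyson's equation $G(V+U)=G(V)+G(V)UG(V+U)$. For a small constant $s_0$ and $\|U\|_2\leq2s_0$, this gives
\begin{equation}\label{eq:stable}
\|G(V+U)\|_*\leq6C_0,\qquad\|G(V+U)-G(V)\|_*\leq C\|U\|_2 .
\end{equation}
By Eqs.~\eqref{eq:conc} and \eqref{eq:hyp}, the event $\mathcal G=\{\|G\|_*\leq6C_0\}$ fails with probability at most $4e^{-s_0^2/W^2}$. This is below $L^{-100}$ if $\epsilon_0$ is small. Every configuration satisfies $\sum_yS_{xy}\leq\eta^{-2}\leq L^2$, hence $\|S\|\leq L^2$ and $\|G\|_*^4\leq4L^6$. Equation~\eqref{eq:torusb} follows.

Since $\partial G_{xy}/\partial V_w=G_{xw}G_{wy}$, the squared gradient of $G_{xy}$ is $(S^2)_{xy}$. Equations~\eqref{eq:poincare}, \eqref{eq:S} and \eqref{eq:torusb} then give $\E\|G-\overline G\|_{o,r}^4\leq C\epsilon^4$. By Markov's inequality, the set
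\begin{equation}
\mathcal A_{o,r}=\bigl\{\|G\|_*\leq3C_0,\ \|G-\overline G\|_{o,r}\leq C\epsilon\bigr\}
\end{equation}
has probability at least $1/4$ for large enough $C$. By Eq.~\eqref{eq:conc}, $V$ lies within a distance $s+4\epsilon$ of this set, except with probability $4L^{-4}e^{-s^2/4W^2}$. We take $4\epsilon_0\leq s_0$, use Eq.~\eqref{eq:stable} and sum over $(o,r)$ to find
\begin{equation}\label{eq:fluct}
\Prob\bigl(\|G-\overline G\|_*>C(\epsilon+s)\bigr)\leq Ce^{-s^2/4W^2}.
\end{equation}

We next consider the response $\psi=G\phi$ to a plane wave $\phi$. Its average $\overline\psi$ is a plane wave with the same momentum. As $\|z-H\|\leq5$, the quantity ${\rm Im}\langle\phi,\psi\rangle=\mp\eta\|\psi\|_2^2$ has a fixed sign and modulus at least $\eta\|\phi\|_2^2/25$. Hence $\|\overline\psi\|_2\geq\eta\|\phi\|_2/25$. This shows that $\overline G(\vec k,z)$ is invertible, and that every configuration satisfies
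\begin{equation}\label{eq:crude}
\|\psi\|_4\leq\|\psi\|_2\leq25L^2\|\overline\psi\|_2\leq CL^{5/2}\|\overline\psi\|_4 .
\end{equation}
The squared gradient of $\psi_x$ is $\sum_wS_{xw}|\psi_w|^2$. With $\delta\psi=\psi-\overline\psi$, Eq.~\eqref{eq:poincare} gives
\begin{equation}
\E\|\delta\psi\|_4^4\leq CW^4\,\E\bigl(\|S\|^2\|\psi\|_4^4\bigr)\leq C\epsilon^4\bigl(\E\|\delta\psi\|_4^4+\|\overline\psi\|_4^4\bigr).
\end{equation}
In the second step we used Eq.~\eqref{eq:S} on $\mathcal G$, and Eq.~\eqref{eq:crude} with $\|S\|\leq L^2$ on its complement. For small $\epsilon_0$ the first term on the right can be moved to the left. Since $|\overline\psi|$ is constant on each sublattice, the Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:corrector}
\E\|\delta\psi\|_2^2\leq C\epsilon^2\|\overline\psi\|_2^2 .
\end{equation}

\subsection{Ward identity and symmetries}

Let $H_{\vec k}=e^{-\mri\vec k\cdot\vec R}He^{\mri\vec k\cdot\vec R}$. We identify $\mathbb C^2$ with the functions that are constant on each sublattice, and normalize scalar products per cell. For unit vectors $v,v'\in\mathbb C^2$ and $z,z'\in\{\pm\mri\eta\}$, define
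\begin{equation}
u=(z-H_{\vec k})^{-1}\cM(\vec k,z)v,\qquad u'=(z'^*-H_{\vec k'})^{-1}\cM(\vec k',z')^\dagger v'.
\end{equation}
Their averages are $v$ and $v'$. The operator $D=z-z'-H_{\vec k}+H_{\vec k'}$ does not contain the disorder, and $\|D\|\leq|z-z'|+C|\vec k-\vec k'|$. Letting $z-H_{\vec k}$ act to the right and $z'-H_{\vec k'}$ to the left, we get
\begin{equation}
\langle v',[\cM(\vec k,z)-\cM(\vec k',z')]v\rangle=\E\langle u',Du\rangle=\langle v',Dv\rangle+\E\langle\delta u',D\,\delta u\rangle .
\end{equation}
The term $\langle v',Dv\rangle$ is the clean part of the left-hand side. Equation~\eqref{eq:corrector} bounds the last term, so that
\begin{equation}\label{eq:lip}
\|\Sigma(\vec k,z)-\Sigma(\vec k',z')\|\leq C\epsilon^2\bigl(|\vec k-\vec k'|+|z-z'|\bigr).
\end{equation}

Symmetry now controls $\Sigma$ at the Dirac points. The rotation by $2\pi/3$ about an \textsc{a}-site commutes with $\overline G$. The two plane waves of momentum $\vec K$ that live on a single sublattice are eigenvectors of this rotation, with different eigenvalues. Thus $\overline G(\vec K,z)$ is diagonal. Next, the operator $\sigma$ equal to $\pm1$ on the two sublattices satisfies $\sigma H(V)\sigma=-H(-V)$. Since $V$ and $-V$ have the same law, $\sigma\overline G(z)\sigma=-\overline G(-z)$. Together these facts give $\Sigma(\vec K,-z)=-\Sigma(\vec K,z)$, and the same holds at $-\vec K$. Equation~\eqref{eq:lip} with $z'=-z$ then gives $\|\Sigma(\pm\vec K,z)\|\leq C\epsilon^2\eta$. A second use of Eq.~\eqref{eq:lip} proves Eq.~\eqref{eq:torusc}.

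\subsection{Self-consistency}\label{sec:close}

We have $\|(z-h)^{-1}\|\leq C/(q+\eta)$. By Eq.~\eqref{eq:torusc}, $\cM^{-1}$ obeys the same type of bound for small $\epsilon_0$. The matrix $\overline G-G_0=\cM^{-1}\Sigma\,(z-h)^{-1}$ is therefore bounded by $C\epsilon^2/(q+\eta)$. By Eq.~\eqref{eq:lip}, its difference quotients between adjacent momenta are bounded by $C\epsilon^2/(q+\eta)^2$. Appendix~\ref{app:clean} turns these two bounds into $\|\overline G-G_0\|_*\leq C\epsilon^2$. With Eq.~\eqref{eq:fluct}, this proves Eq.~\eqref{eq:torusa}.

Take $s$ to be a large constant times $W$, and then $\epsilon_0$ small. We find that assumption~\eqref{eq:hyp} implies the stronger statement $\Prob(\|G\|_*\leq2C_0)\geq1/2$. Now fix $L$ and $\eta$, and raise the disorder strength from zero, keeping the variables $V_x/W$ fixed. The norm $\|G\|_*$ is Lipschitz in $W$, with a constant that depends only on $L$. The stronger statement at $W$ thus implies Eq.~\eqref{eq:hyp} on an interval $[W,W+\delta_L]$, with $\delta_L>0$ independent of $W$. As Eq.~\eqref{eq:hyp} holds at $W=0$, finitely many steps extend it to all $\epsilon\leq\epsilon_0$. This completes the proof of Eqs.~\eqref{eq:torus}.

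For comparison, the Born approximation gives $\Sigma(\mri\eta)\approx-\mri\eta W^2\ln(3/\eta)/(6\pi\sqrt3)$ at small $\eta$. Equation~\eqref{eq:torusc} with $\eta=1/L$ shows that the exact self-energy at the Dirac points does not exceed this order, down to $\eta\sim\exp(-\epsilon_0^2/W^2)$.

\section{Gluing method}\label{sec:glue}

Equations~\eqref{eq:torus} concern a finite periodic sample at a complex energy. We need two more tools to reach real energies and infinite systems.

\subsection{Triangle inequality for the Green's function}

Let $A$ be a real symmetric matrix on $n$ sites, equal to a fixed matrix plus the random potential. For real $E$, let $G=(E-A)^{-1}$ and define
\begin{equation}
d(x,y)=-\ln|WG_{xy}|,\qquad d_+=\max(d,0).
\end{equation}
For any three sites, not necessarily distinct, there is a random variable $\zeta_{xwy}\geq0$ such that
\begin{equation}\label{eq:triangle}
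d(x,y)\leq d(x,w)+d(w,y)+\zeta_{xwy},\qquad\Prob(\zeta_{xwy}>s)\leq8e^{-s}.
\end{equation}

The proof uses the rank-one structure familiar from the fractional moment method~\cite{am}. Freeze all on-site energies except $v=V_w$. By Cramer's rule, $G_{xy}$ is a ratio of two affine functions of $v$. If it vanishes identically, so does its derivative $G_{xw}G_{wy}$, and we may take $\zeta_{xwy}=0$. Otherwise
\begin{equation}
\frac{G_{xw}G_{wy}}{G_{xy}}=\partial_v\ln|G_{xy}|=\frac1{v-v_1}-\frac1{v-v_2},
\end{equation}
where either pole may be absent. Let $\zeta_{xwy}$ be the positive part of $\ln|WG_{xw}G_{wy}/G_{xy}|$. It exceeds $s$ only if $v$ lies within $2We^{-s}$ of a pole, which proves Eq.~\eqref{eq:triangle}.

We also need an estimate for a single bond $\langle x,y\rangle$. Suppose that $|E|\leq1$, and that the rows of $A$ at $x$ and at its neighbors are those of the lattice or of a tube. Appendix~\ref{app:bond} shows that
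\begin{equation}\label{eq:bond}
\Prob\bigl(d(x,y)>C\ln(n/W)+6s\bigr)\leq6e^{-s},\qquad s\geq0 .
\end{equation}

\subsection{A block in an arbitrary environment}\label{sec:block}

From now on we set
\begin{equation}
L=L_W,\qquad\eta=L^{-2/3},
\end{equation}
with $\sqrt b\leq\min(\epsilon_0,s_0/2)$. The constant $b$ is reduced once more in Sec.~\ref{sec:xi}, and $W_0$ is chosen last. Since $1/W$ is of order $\sqrt{\ln L}$, any power of $1/W$ is smaller than any given positive power of $L$ when $W_0$ is small.

Let $\Lambda$ be a rhombus of $L\times L$ cells, and $Q$ its central rhombus of $L/3\times L/3$ cells. The boundary of $\Lambda$ consists of its sites that have a neighbor outside, and the other sites form the interior. An \emph{extension} of $\Lambda$ is a real symmetric matrix $A(V)=A_0+\sum_{x\in\Lambda}V_x|x\rangle\langle x|$ on a finite set containing $\Lambda$, where $A_0$ is nonrandom and agrees with $H_0$ in every interior row. We will meet three examples:
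\begin{itemize}
\item the periodic Hamiltonian $P(V)$ on $\Lambda$;
\item a larger sample whose potential outside $\Lambda$ is frozen;
\item the matrix obtained from such a sample by eliminating the outside sites at a real energy, which adds a real self-energy on the boundary.
\end{itemize}
Write $G^{P}=(\mri\eta-P)^{-1}$. Equation~\eqref{eq:torusa} with $s=2\sqrt b$ gives, with $C$ independent of $b$,
\begin{equation}\label{eq:goodblock}
\Prob\bigl(\|G^P-G_0\|_*>C\sqrt b\bigr)\leq C/L .
\end{equation}

Let $\nu_x(E)$ be the density of $\E\mu_x$. We claim that every extension satisfies
\begin{equation}\label{eq:local}
\frac1{|Q|}\sum_{x\in Q}\nu_x(E)\leq L^{-1/6}\qquad\text{for almost every }|E|\leq\eta .
\end{equation}
The idea is that redrawing the potential in $Q$ moves few levels across $E$, so a single site of $Q$ can move a level across $E$ only rarely. Below, $\|\cdot\|_{L^2}$ is the root mean square over the disorder.

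\subsubsection{Level counting on the torus}

Let $F(t)=t/\sqrt{t^2+\eta^2}$. For $|E|\leq2\eta$ one has
\begin{equation}
|{\rm sgn}(t-E)-F(t)|\leq\frac{10\eta^2}{t^2+\eta^2},\qquad0\leq F'(t)\leq\frac\eta{t^2+\eta^2},
\end{equation}
where ${\rm sgn}\,0=-1$. With $S_{xy}=|G^P_{xy}|^2$, the diagonal entries of $(P^2+\eta^2)^{-1}$ are the row sums of $S$. The first inequality therefore gives
\begin{equation}
\bigl|\cN(P,E)-L^2+\tfrac12\tr F(P)\bigr|\leq C\eta^2L^2\|S\|.
\end{equation}
Since $\partial\tr F(P)/\partial V_x=F'(P)_{xx}$, the second inequality bounds the squared gradient of $\tr F(P)$ by $2\eta^2L^2\|S\|^2$. The sublattice symmetry gives $\E\tr F(P)=0$. Equations~\eqref{eq:poincare}, \eqref{eq:S} and \eqref{eq:torusb}, together with $\eta L\geq1$, now yield
\begin{equation}\label{eq:count}
\|\cN(P,E)-L^2\|_{L^2}\leq C\eta^2L^2\ln L,\qquad|E|\leq2\eta .
\end{equation}

\subsubsection{Exchanging the central regions}

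Let $V'$ be obtained from $V$ by redrawing the potential in $Q$ independently. We compare $A(V')$ with $A(V)$ through a rotation of the kind used to prove excision in index theory. Choose angles $\vartheta_x$ equal to $\pi/2$ on $Q$ and its neighbors, equal to zero outside the interior of $\Lambda$, and changing by at most $C/L$ along a bond. In the direct sum $A(V')\oplus P(V)$ each site of $\Lambda$ appears twice. Let $\mathcal O$ rotate the two copies of $x$ by the angle $\vartheta_x$.

Conjugation by $\mathcal O$ exchanges the two potentials on $Q$. It leaves them unchanged on the rest of $\Lambda$, where they coincide. On a bond with an interior endpoint, it multiplies the hopping by a rotation of angle $\vartheta_y-\vartheta_x$. All other entries are unaffected. Hence
\begin{equation}
\mathcal O^{\rm T}\bigl[A(V')\oplus P(V)\bigr]\mathcal O=A(V)\oplus P(V')+Y,
\end{equation}
where $Y$ is supported on $\Lambda\setminus Q$. Its blocks within each copy have norm at most $C/L^2$, and its blocks between the copies have norm at most $C/L$. Let $\Pi$ project on $\Lambda\setminus Q$. Then $Y\geq-(\gamma\Pi\oplus\eta)$ with $\gamma=C/(\eta L^2)$, and the min-max principle gives
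\begin{equation}\label{eq:exchange}
\cN(A(V'),E)+\cN(P(V),E)\leq\cN(A(V)-\gamma\Pi,E)+\cN(P(V'),E+\eta).
\end{equation}

Fix $|E|\leq\eta$, and let $\Phi(V_Q)$ be the average of $\cN(A,E)$ over the potential in $\Lambda\setminus Q$. Lowering one of the averaged $V_x$ by $\gamma$ raises this average by at most $\gamma/W$, because $\cN$ is monotone in $V_x$ and varies by at most one. The term $-\gamma\Pi$ thus costs at most $2L^2\gamma/W$. We average Eq.~\eqref{eq:exchange} over $\Lambda\setminus Q$ and use the identity $\Var\Phi=\E[\Phi(V'_Q)-\Phi(V_Q)]_+^2$. With Eq.~\eqref{eq:count} we obtain
\begin{equation}\label{eq:varPhi}
\sqrt{\Var\Phi}\leq\frac C{\eta W}+C\eta^2L^2\ln L\leq L^{7/10}.
\end{equation}

\subsubsection{Local density of states}

Let $\varphi_x(v)$ be the average of $\cN(A,E)$ at fixed $V_x=v$. The centered variables $\varphi_x(V_x)$, $x\in Q$, are projections of $\Phi$ on mutually orthogonal subspaces. Hence $\sum_{x\in Q}\Var\varphi_x\leq\Var\Phi$, and the mean of $\sqrt{\Var\varphi_x}$ over $Q$ is at most $CL^{-3/10}$.

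Put $s=L^{-1/5}$ and $v_s=(\frac12-s)W$. By Eq.~\eqref{eq:average}, the values $|V_x|\leq v_s$ contribute $\Delta_x/W$ to $\nu_x(E)$, where $\Delta_x=\varphi_x(-v_s)-\varphi_x(v_s)$. The function $\varphi_x$ is monotone, and each of the events $V_x>v_s$ and $V_x<-v_s$ has probability $s$. Thus $\Var\varphi_x\geq s\Delta_x^2/4$. The mean of $\Delta_x/W$ over $Q$ is therefore at most $CL^{-1/5}/W$.

For the remaining values of $V_x$ we have $|V_x-E|\geq W/4$. An eigenvector at energy $E$ obeys $(V_x-E)\psi_x=\sum_y\psi_y$, where $y$ runs over the three neighbors of $x$. Hence $\mu_x\leq48W^{-2}\sum_y\mu_y$ on $[-\eta,\eta]$. We average each $\mu_y$ over $V_y$ with Eq.~\eqref{eq:average}. These values of $V_x$ have probability $2s$, so they contribute at most $288s/W^3$ to $\nu_x(E)$. The two contributions add up to at most $CW^{-3}L^{-1/5}\leq L^{-1/6}$, which proves Eq.~\eqref{eq:local}.

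\section{Results}\label{sec:results}

\subsection{Localization length $\xi$}\label{sec:xi}

Fix $|E|\leq\eta/2$ and put $r=L^{1/40}$. Let $Q'$ be the set of sites at distance more than $3r$ from the complement of $Q$. Let $A$ be any extension defined on $\Lambda$ itself, and let $G=(E-A)^{-1}$. We first show that, for any Bravais vector $\vec u$ with $|\vec u|\leq r$,
\begin{equation}\label{eq:step}
\frac1{|Q'|}\sum_{x\in Q'}\E\,d_+(x,x+\vec u)\leq C\sqrt r\,\ln L .
\end{equation}
A step of length $r$ thus costs much less than $r$. We then add up such steps along the tube.

\subsubsection{From complex to real energy}

Let $G^A=(\mri\eta-A)^{-1}$, and let $\chi$ project on the interior of $\Lambda$. Since $A\chi=P\chi$, we have $G^A\chi-\chi G^P=G^A[P,\chi]G^P$. The commutator is supported at a distance at least $cL$ from $Q$, and $\eta L=L^{1/3}$. Equation~\eqref{eq:ct} and $\|G^A\|\leq1/\eta$ give
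\begin{equation}\label{eq:AP}
|G^A_{xy}-G^P_{xy}|\leq L^{-10},\qquad x,y\in Q.
\end{equation}
The spectral decomposition of $A$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:R}
|G_{xy}-G^A_{xy}|\leq\sqrt{\tau_x\tau_y},\qquad\tau_x=\int\frac{|E-\mri\eta|}{|E-t|\,|\mri\eta-t|}\,\mu_x(dt).
\end{equation}

Let $\mathcal W$ be the event that $A$ has no eigenvalue within $L^{-3}$ of $E$. By Wegner's bound it fails with probability at most $4/(WL)$. For $|t|\leq\eta$, the integrand in $\tau_x$ is at most $2/|E-t|$. By Eq.~\eqref{eq:local}, this range contributes at most $CL^{-1/6}\ln L$ to the mean over $Q$ of $\E(\tau_x1_{\mathcal W})$. For $|t|>\eta$, the integrand is at most $C\eta/(t^2+\eta^2)$, so this range contributes at most $C|{\rm Im}\,G^A_{xx}|$ to $\tau_x$. We have $|{\rm Im}\,G^P_{xx}|=\eta\sum_yS_{xy}$. By Eqs.~\eqref{eq:AP}, \eqref{eq:S} and \eqref{eq:torusb}, the mean of this second contribution is at most $C\eta\ln L$. Altogether
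\begin{equation}\label{eq:meanR}
\frac1{|Q|}\sum_{x\in Q}\E(\tau_x1_{\mathcal W})\leq L^{-1/7}.
\end{equation}

For $x\in Q'$, let $\mathcal F_x$ be the event that $\mathcal W$ holds, that $\tau_y\leq r^{-2}$ for all $|y-x|\leq3r$, and that $\|G^P-G_0\|_*\leq C\sqrt b$ as in Eq.~\eqref{eq:goodblock}. Markov's inequality and a sum over $y$ give
\begin{equation}\label{eq:bad}
\frac1{|Q'|}\sum_{x\in Q'}\bigl[1-\Prob(\mathcal F_x)\bigr]\leq Cr^4L^{-1/7}+\frac C{WL}\leq\frac1r .
\end{equation}

\subsubsection{Propagation within a block}

Assume that $\mathcal F_x$ holds. Take two sites $y,y'$ within $2r$ of $x$, at a distance $\rho\in[\rho_0,r]$ from each other, where $\rho_0$ is a large constant. Consider the pairs $(w,w')$ with $|w-y|\leq\rho/4$ and $|w'-y'|\leq\rho/4$. By Appendix~\ref{app:clean}, the $\ell^4$ norm of $G_0$ over these pairs is at least a constant $c$. By Eq.~\eqref{eq:cover}, that of $G^P-G_0$ is at most $C\sqrt b$. We now fix $b$ so that $C\sqrt b\leq c/2$.

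There are at most $C\rho^4$ such pairs, so one of them has $|G^P_{ww'}|\geq c/\rho$. By Eqs.~\eqref{eq:AP} and \eqref{eq:R}, $G_{ww'}$ differs from $G^P_{ww'}$ by at most $2r^{-2}$. Hence $d(w,w')\leq\ln(Cr/W)\leq\ln L$.

Let $\zeta$ be the largest of the variables in Eq.~\eqref{eq:triangle}, over all triples in $\Lambda$, and of $d_+$ over all bonds in $Q$. These are at most $CL^6$ variables, so Eqs.~\eqref{eq:triangle} and \eqref{eq:bond} give $\|\zeta\|_{L^2}\leq C\ln L$. For the pair just found,
\begin{equation}
d(y,y')\leq d(y,w)+d(w',y')+\ln L+2\zeta .
\end{equation}
One distance $\rho$ has been replaced by two distances of at most $\rho/4$.

We iterate this step, starting from $(x,x+\vec u)$. The new sites stay within $r/3$ of the two initial ones, so the step always applies. Once a distance falls below $\rho_0$, a path of bounded length gives $d\leq C\zeta$. The resulting binary tree has depth at most $\log_4r$, hence at most $C\sqrt r$ nodes. On $\mathcal F_x$ we thus have $d(x,x+\vec u)\leq C\sqrt r\,(\zeta+\ln L)$.

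When $\mathcal F_x$ fails, a path of at most $Cr$ bonds still gives $d(x,x+\vec u)\leq Cr\zeta$. By the Cauchy--Schwarz inequality and Eq.~\eqref{eq:bad}, these configurations contribute at most $Cr\|\zeta\|_{L^2}r^{-1/2}$ to the left side of Eq.~\eqref{eq:step}. This proves Eq.~\eqref{eq:step}.

\subsubsection{Propagation along the tube}

Consider a tube with $L_M\geq10L$, and let $d$ now refer to its Green's function at energy $E$. In both the zigzag and the armchair configuration, the axis is parallel to a Bravais vector. We choose such a vector $\vec u$ with $r/2\leq|\vec u|\leq r$. We call bulk the set of sites at distance at least $10L$ from both ends.

For large $N$, the bulk can be covered by translates of $Q'$ that meet it and whose total size is at most $C$ times its own. The corresponding translates of $\Lambda$ fit in the tube. For each of them, freeze the outside potential and eliminate the outside sites. The restriction of the Green's function to the block is then $(E-A)^{-1}$ for an extension $A$, and Eq.~\eqref{eq:step} applies. The mean of $\E\,d_+(x,x+\vec u)$ over the bulk is therefore at most $C\sqrt r\ln L$.

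The bulk is a disjoint union of maximal progressions $x,x+\vec u,x+2\vec u,\dots$, and the same bound must hold for the mean over at least one of them. This progression has at most $2L_N/r$ steps. We join its ends to a site $x_1$ of the first slice and a site $x_N$ of the last slice, using at most $CL$ bonds. Equations~\eqref{eq:triangle} and \eqref{eq:bond}, applied to the whole tube, give
\begin{equation}
\E\,d(x_1,x_N)\leq C\,\frac{L_N}{\sqrt r}\,\ln L+CL\ln\frac{L_NL_M}W .
\end{equation}
The trace in Eq.~\eqref{eq:lambda} is at least $|G_{x_1x_N}|^2$. Dividing by $L_N$ and letting $N\to\infty$, we obtain
\begin{equation}
\frac1{\lambda_M}\leq CL^{-1/80}\ln L\leq L^{-1/100}.
\end{equation}
This is Eq.~\eqref{eq:mainxi}. It bounds the asymptotic decay rate, with all rare configurations included.

\subsection{Density of states}

On a large torus all sites are equivalent, so $\nu_x(E)$ equals the DoS of the torus. Freezing the potential outside a block $\Lambda$ produces an extension. Equation~\eqref{eq:local}, averaged over the frozen potential, bounds this DoS by $L^{-1/6}$ for almost every $|E|\leq\eta$. The bound does not depend on the size of the torus and passes to the limit. This is the upper bound in Eq.~\eqref{eq:mainDoS}.

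For the lower bound, we follow the strategy of Refs.~\cite{wegner,hislop} and push a level across $E$ by shifting the potential in a finite region. A smooth trial state shows that a radius of order $1/W$ is enough. Rare regions play a similar role in Weyl semimetals~\cite{nhs,wilson}.

Let $\mathcal D$ be a disc of radius $\ell$ in a large torus. Multiply a plane wave of momentum $\vec K$ by a tent function of radius $\ell-2$ with the same centre. The resulting state $\psi$ has no hopping out of $\mathcal D$, and $\|H_0\psi\|_2\leq(C/\ell)\|\psi\|_2$. We choose $\ell$ of order $1/W$ such that $C/\ell<W/8$.

Let $|E|\leq W/8$ and freeze the potential outside $\mathcal D$. The Schur complement of $H-E$ on $\mathcal D$ has the form $Z+V_{\mathcal D}$, with $Z$ independent of $V_{\mathcal D}$. By additivity of inertia, $\cN(H,E)-\cN(Z+V_{\mathcal D},0)$ does not depend on $V_{\mathcal D}$. Since $Z\psi=(H_0-E)\psi$, the matrix $Z$ has an eigenvalue in $(-W/4,W/4)$.

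Let $I$ be the indicator of the event $\cN(Z+V_{\mathcal D},0)>\cN(Z+W/4,0)$. It equals one if $V_x\leq-W/4$ throughout $\mathcal D$, and zero if $V_x\geq W/4$ throughout $\mathcal D$. Both cases have probability $4^{-|\mathcal D|}$, so $\Var I\geq\frac124^{-|\mathcal D|}$. Let $p_x$ be the probability that $I$ changes when $V_x$ goes from $-W/2$ to $W/2$. The Efron--Stein inequality~\cite{efron}, which bounds a variance by the sum of the mean one-variable variances, gives $\Var I\leq\frac14\sum_xp_x$. By Eq.~\eqref{eq:average}, the average of $p_x$ over the frozen potential is at most $W\nu_x(E)$. Since $|\mathcal D|\leq C/W^2$, we conclude that
\begin{equation}
\nu(E)\geq\frac{2\cdot4^{-|\mathcal D|}}{W|\mathcal D|}\geq e^{-C/W^2}\qquad\text{for almost every }|E|\leq W/8 .
\end{equation}
This completes the proof of Eq.~\eqref{eq:mainDoS}.

\section{Conclusion}\label{sec:conclusion}

We have shown that weak uncorrelated disorder leaves the Green's function of the honeycomb lattice close to the clean one, near the Dirac points, up to lengths $\exp(c/W^2)$. From this we deduced that $-\ln\nu$ is of order $1/W^2$ around the charge neutrality point, and that $\ln\xi$ is at least of that order. The form of the DoS inferred in Ref.~\cite{lee} from the SCBA and from numerics is thus a property of the exact model. Equation~\eqref{eq:torusa} also supports the view, expressed there, that exponentially large samples are needed to reach the scaling regime at $E=0$.

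We have not evaluated $b$ or $W_0$, and the powers of $L_W$ are not optimized, so we make no quantitative comparison with existing simulations. Our bounds neither confirm nor exclude the SCBA constant $6\pi\sqrt3$. An upper bound on $\xi$, or a proof of one-parameter scaling, would require control of lengths at which the effective disorder is no longer weak.

\appendix

\section{Estimates on the clean lattice Green's function}\label{app:clean}

\subsection{Translation-invariant operators}

Let $X$ act on plane waves of the torus as the matrix $m(\vec k)$, and let $\vec b_1,\vec b_2$ be the reciprocal basis. Write $\nabla_jm=L[m(\vec k+\vec b_j/L)-m(\vec k)]$. We show that
\begin{equation}
\|m\|\leq(q+1/L)^{-1}\quad\text{and}\quad\|\nabla_jm\|\leq(q+1/L)^{-2}\qquad\text{imply}\qquad\|X\|_*\leq C .
\end{equation}
For $\eta\geq1/L$, the matrix $(z-h)^{-1}$ satisfies these conditions up to a constant factor, which gives $\|G_0\|_*\leq C_0$.

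Let $X(\vec R)$ be the kernel between cells. Since a disc of radius $r$ holds at most $C(1+r)^2$ sites, it suffices to bound the $\ell^4$ norm of $X(\vec R)$ on $|\vec R|\geq r-1$ by $C(1+r)^{-1/2}$, for $r\leq CL$. The Hausdorff--Young inequality bounds the $\ell^4$ norm of a kernel by the $L^{4/3}$ norm of its symbol, for the normalized sum over momenta. This settles the case $r\leq2$.

For $r>2$, let $\chi(\vec k)$ vanish for $q\leq1/r$, equal one for $q\geq2/r$, and be linear in $q$ in between. The $L^{4/3}$ norm of $(1-\chi)m$ is at most $Cr^{-1/2}$. Next, $\|\nabla_j(\chi m)\|\leq C(q+1/r)^{-2}$, a function whose $L^{4/3}$ norm is at most $Cr^{1/2}$. The operation $\nabla_j$ multiplies the modulus of the kernel by $L|e^{\mri\vec b_j\cdot\vec R/L}-1|$, which exceeds $c|\vec R|$ for at least one $j$. The kernel of $\chi m$ thus also has $\ell^4$ norm at most $Cr^{-1/2}$ on $|\vec R|\geq r-1$.

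\subsection{Lower bound}

Consider the infinite clean lattice at zero energy, an \textsc{a}-site $x$ and a \textsc{b}-site $y$, with $x-y=\rho(\cos\theta,\sin\theta)$. The inverse of the adjacency matrix has the known asymptotics~\cite{kenyon}
\begin{equation}
G_{0,xy}=\frac{\sqrt3}{\pi\rho}\sin\bigl(\vec K\cdot(x-y)-\theta\bigr)+O(\rho^{-2}),
\end{equation}
whose leading term comes from linearizing $f$ at $\pm\vec K$. At $z=\mri\eta$ the symbol $f/|f|^2$ becomes $f/(|f|^2+\eta^2)$, which changes the kernel by at most $C\eta$. With the parameters of Sec.~\ref{sec:xi}, the periodic images are negligible by Eq.~\eqref{eq:ct}. Both corrections are much smaller than $1/r$.

Translating $x$ by $\vec a_2$ shifts the argument of the sine by $2\pi/3+O(1/\rho)$. Among three consecutive translates, one therefore has $|G_{0,xy}|\geq c/\rho$, provided $\rho$ is large and at most of order $r$. Two discs of radius $\rho/4$ with centres a distance $\rho\in[\rho_0,r]$ apart thus contain at least $c\rho^4$ such pairs. The $\ell^4$ norm of $G_0$ between the discs is bounded below by a constant.

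\section{Properties of the norm}\label{app:norm}

Let $r\geq0$ be real and $0<\kappa\leq1$. A disc of radius $r$ is covered by at most $C_\kappa$ site-centred discs of radius $\lfloor\kappa r\rfloor$. Hence
\begin{equation}\label{eq:cover}
\sum_{|x-o|\leq r}\ \sum_{|y-x|\geq\kappa r}\bigl(|X_{xy}|^4+|X_{yx}|^4\bigr)\leq C_\kappa\|X\|_*^4 .
\end{equation}

\subsection{A Hardy--Littlewood--Sobolev inequality}

Let $|X|$ be the matrix with entries $|X_{xy}|$. We claim that
\begin{equation}\label{eq:hls}
\bigl\||X|g\bigr\|_4\leq C\|X\|_*\|g\|_{4/3}.
\end{equation}
The proof splits space according to mass, in the manner of Christ and Kiselev~\cite{christ}. Take $\|X\|_*=1$. Let $\Gamma<\infty$ be the maximum of $\sum_{x,y}|X_{xy}|(\omega_x\omega_y)^{3/4}$ over probability measures $\omega$ on the torus. It suffices to show that $\Gamma\leq C$. Indeed, for two unit vectors $g,g'$ of $\ell^{4/3}$, one may then take $2\omega=|g|^{4/3}+|g'|^{4/3}$, and Eq.~\eqref{eq:hls} follows by duality.

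Any disc of radius $2r$ is covered by at most $n_0$ site-centred discs of radius $r/2$, for an absolute constant $n_0$. Put $\delta=1/(2n_0)$. Let $\omega$ be a maximizer. Let $r$ be the smallest radius of a closed site-centred disc of mass at least $\delta$, and let $o$ be the centre of such a disc.

If $r=0$, the terms with $x=o$ or $y=o$ add up to at most 2, by H\"older's inequality. By homogeneity, the others add up to at most $(1-\delta)^{3/2}\Gamma$. Hence $\Gamma\leq C$.

If $r>0$, minimality shows that the disc of radius $2r$ about $o$ has mass at most $1/2$. Divide the annulus between the radii $r$ and $2r$ into $j$ shells of equal width. One of them has mass at most $1/j$, and the disc that it surrounds has a mass $p\in[\delta,1/2]$. The pairs with one site on each side of this shell contribute at most a constant $C_j$, by H\"older's inequality and Eq.~\eqref{eq:cover}. Every other pair lies in the union of the shell with its inside, or in the union of the shell with its outside. Thus
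\begin{equation}
\Gamma\leq C_j+\bigl[(p+1/j)^{3/2}+(1-p)^{3/2}\bigr]\Gamma .
\end{equation}
For a large fixed $j$, the bracket is below $1-c$ on all of $[\delta,1/2]$. Again $\Gamma\leq C$.

\subsection{Products}

Fix $(o,r)$. Let $X^\flat$ be the restriction of $|X|$ to the pairs with $|x-o|\leq2r$ and $|y-x|\geq r/2$. By Eq.~\eqref{eq:cover}, its entries have $\ell^4$ norm at most $C\|X\|_*$. Let $(x,y)\in\mathcal P_{o,r}$, and let $w$ be any site. Either $|w-x|\geq r/2$, or else $|w-o|\leq2r$ and $|y-w|\geq r/2$. On $\mathcal P_{o,r}$ we therefore have, entry by entry,
\begin{equation}\label{eq:split}
|XUY|\leq X^\flat|U||Y|+|X||U|Y^\flat .
\end{equation}
H\"older's inequality gives $\|Ug\|_{4/3}\leq\|U\|_2\|g\|_4$. We apply this and Eq.~\eqref{eq:hls} to each column of $Y^\flat$, and sum the fourth powers. The last term in Eq.~\eqref{eq:split} then has $\ell^4$ norm at most $C\|X\|_*\|U\|_2\|Y\|_*$. The other term is treated row by row. Since $\|\cdot\|_*$ is invariant under transposition, Eq.~\eqref{eq:algebra} follows.

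To prove Eq.~\eqref{eq:S}, split $S$ into its diagonal and at most $C\ln L$ pieces with $r\leq|x-y|<2r$, where $r=1,2,4,\dots$ The diagonal has norm at most $\|G\|_*^2$. For each piece, partition the rows into sets contained in discs of radius $r$, whose centres are at least $r$ apart. Each resulting block has Hilbert--Schmidt norm at most $\|G\|_*^2$. Its columns lie in the concentric disc of radius $3r$, and these larger discs have bounded overlap. Each piece thus has operator norm at most $C\|G\|_*^2$, which gives the first bound.

For the second bound, Eq.~\eqref{eq:split} gives $S^2\leq S^\flat S+SS^\flat$ on $\mathcal P_{o,r}$. The Hilbert--Schmidt norm of $S^\flat$ is at most $C\|G\|_*^2$. That of the right-hand side is therefore at most $C\|S\|\,\|G\|_*^2\leq C\ln L\,\|G\|_*^4$.

\section{The Green's function on a bond}\label{app:bond}

Let $\mathcal X$ consist of $x$ and its neighbors, at most four sites in all. Let $A'$ be the restriction of $A$ to the other sites, and $T$ the hopping between the two sets. The restriction of $G$ to $\mathcal X$ is $(\Xi-V_{\mathcal X})^{-1}$, where
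\begin{equation}
\Xi=(E-H_0)|_{\mathcal X}-T(E-A')^{-1}T^{\rm T}
\end{equation}
is independent of $V_{\mathcal X}$. Row $x$ of $T$ vanishes, so $\Xi_{xy}=1$.

By Wegner's bound, $\|(E-A')^{-1}\|\leq ne^s/W$ except with probability $2e^{-s}$. In that case $|\det(\Xi-V_{\mathcal X})|\leq(Cne^s/W)^4$.

Let $V_1,V_2$ be the potentials at the other two neighbors of $x$. Because $\Xi_{xy}=1$, the cofactor that gives $G_{xy}$ has the form $\pm[(V_1+\alpha)V_2+\beta V_1+\beta']$, with coefficients that depend only on $\Xi$. Averaging over $V_1$ shows that $|V_1+\alpha|\geq We^{-s}$ except with probability $2e^{-s}$. Averaging next over $V_2$ shows that the cofactor has modulus at least $(We^{-s})^2$, except with total probability $4e^{-s}$. If $x$ has fewer than three neighbors, the same bound holds with fewer variables. Cramer's rule now gives Eq.~\eqref{eq:bond}.

\end{document}
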